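\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{alg}{Algorithm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\title{Deterministic computation of the characteristic polynomial\\
of an integer matrix in matrix multiplication time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the characteristic polynomial of any $n\times n$ matrix with
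$b$-bit integer entries can be computed deterministically in
$\Ot(n^{\omega+\nu}b)$ bit operations, where $\omega$ is the exponent of
matrix multiplication and $\nu>0$ is arbitrary. The best earlier exponents
known to us are $\omega+1$ for deterministic algorithms and, for randomized
algorithms, that of Kaltofen and Villard, which is $5/2$ even if $\omega=2$.
The algorithm alternately lengthens and narrows a block Krylov sequence. The
terms of this sequence grow by a fixed number of digits per step, so that a
low-precision extrapolation can be rounded to the exact result. The sequence
is narrowed by a greedy choice of columns, guided by determinants formed from
block triangular Toeplitz matrices. Nothing is assumed about the Jordan
structure. As a consequence, all eigenvalues can be computed to forward error
$2^{-b}$ at the same cost.
\end{abstract}

\noindent\textbf{Key words.} Characteristic polynomial, bit complexity, block
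Krylov methods, block Toeplitz matrices, derandomization, eigenvalues.

\smallskip
\noindent\textbf{AMS subject classifications.} 68W30, 68Q25, 65F15, 15B05

\section{Introduction}

Let $A\in\ZZ^{n\times n}$ satisfy $\norm{A}\le2^b$, and consider the exact
computation of
\begin{equation}\label{eq:chi}
\chi_A(z)=\det(zI-A).
\end{equation}
The input and the output both have $O(n^2b)$ bits. However, a single
coefficient of $\chi_A$ can have $nb$ bits, and carrying numbers of that
length through a computation costs an extra factor $n$. It has been a
long-standing problem in exact linear algebra whether this factor can be
avoided, so that \eqref{eq:chi} costs about as much as one product of two
matrices like $A$. We show that it can, for every $A$ and without
randomization (Theorem~\ref{thm:main}).

Our starting point is an idea of Koskela, Jarlebring and Hochstenbach
\cite{KJH}, developed for ODEs that depend polynomially on a parameter. They
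let a matrix polynomial act on truncated Taylor series through a block lower
triangular Toeplitz matrix. They observe that the $i$th Krylov vector then has
only $O(i)$ nonzero blocks, so that truncation at an order proportional to the
number of steps causes no error at all. We use this observation with binary
digits in the role of Taylor coefficients. For $B=4^{-b}A$ and integer matrices
$X\in\ZZ^{m\times n}$, $Y\in\ZZ^{n\times m}$, the terms of the sequences
\begin{equation}\label{eq:seq}
H_i=XB^iY,\qquad \tau_i=\tr B^i
\end{equation}
end after $2bi$ binary places. For well chosen $X$ and $Y$, about
$\ell\approx n/m$ terms determine the sequences. It therefore suffices to
extrapolate with $O(b\ell)$ digits in order to double the number of
\emph{exactly} known terms, and this costs $\Ot(m^\omega\ell^2b)$, which is
within $\Ot(n^\omega b)$. Once the sequences are longer, $m$ can be decreased.
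We start from $X=Y=I$ and stop when $\tau_1,\dots,\tau_n$, and hence $\chi_A$,
are known.

The difficulty lies in decreasing $m$. An eigenvalue of geometric multiplicity
greater than $m$ cannot be captured by $m$ columns. At a limited precision the
same holds for a tight cluster. Moreover, any fixed choice of columns misses a
large invariant subspace of some matrix. We therefore choose the columns
adaptively, together with a scalar polynomial that suppresses what they miss.
This is done in the Toeplitz representation of \cite{KJH}. The algorithm is
derived in Section~\ref{sec:alg}, the choice of columns is analyzed in
Section~\ref{sec:theory}, and the operations are counted in
Section~\ref{sec:cost}.

The result is related to several lines of work. Over a field, $\chi_A$ can be
computed in $O(n^\omega)$ arithmetic operations \cite{NP}, improving the bound
of Keller-Gehrig \cite{KG} by a logarithmic factor. With Chinese remaindering
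this gives $\Ot(n^{\omega+1}b)$ bit operations, the best deterministic bound
known to us. Kaltofen and Villard \cite{KV} obtained the exponent $2.698$ with
a Monte Carlo algorithm based on the sequence $H_i$ for one fixed block size.
Their exponent improves with $\omega$, but it equals $5/2$ for $\omega=2$. The
exponent $\omega$ has been reached for the determinant \cite{Sto} and the Smith
form \cite{BLS20} by Las Vegas algorithms, and deterministically for linear
systems \cite{BLS19}.

The closest recent result is due to Villard \cite{Vil}, who computes $\chi_A$
over any commutative ring in $O(n^\omega)$ operations without division. That
bound counts ring operations. Applied modulo an integer large enough to
determine $\chi_A$, it again gives $\Ot(n^{\omega+1}b)$ bit operations. We
claim no priority for the plan of trading block size for length. It goes back
to \cite{KG} and may be shared with \cite{Vil}, whose algorithm we have not
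compared with ours in detail. Our contribution is a deterministic bound on the
bit complexity that holds for all integer matrices.

Several tools are borrowed. The extrapolation is a regularized pseudoskeleton
approximation \cite{GTZ}. The columns are drawn from a rank condenser,
cf.~\cite{FG}, which we build from Pauli matrices indexed by a small-bias set,
following \cite{AS,AGHP}. The potential in Section~\ref{sec:theory} is a
regularized form of the capacity used in operator scaling \cite{Gur}. Toeplitz
systems are solved by the recursion of \cite{BA,Morf}, with an error analysis
in the manner of \cite{DDH}.

The notation is as follows. We write $\norm{\cdot}$ and $\norm{\cdot}_F$ for
the spectral and Frobenius norms, and $\preceq$ for the order of symmetric
matrices. For a matrix polynomial $W=\sum_jW_jz^j$ we set
$|W|=\sum_j\norm{W_j}$. The symbol $\Ot$ hides polylogarithmic factors. We let
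$\omega>2$ be any number such that $m\times m$ matrices of $\beta$-bit integers
can be multiplied in $\Ot(m^\omega\beta)$ bit operations. Every number above
the algebraic exponent in characteristic zero qualifies; the preprint
\cite{OAI} bounds that exponent by $9/4$. By Kronecker substitution, a product
of such matrix polynomials of degree $d$ costs $\Ot(m^\omega d\beta)$.

\section{Derivation of the algorithm}\label{sec:alg}

We fix an integer $\kappa\ge2$. By padding $A$ with zeros and increasing $b$,
we may assume that $n$ is a power of two, that $n$ is larger than any required
constant depending on $\kappa$, and that $b\ge(\log_2n)^2$ is an integer. We
set
\begin{equation}\label{eq:param}
s=2^{\lceil\kappa^{-2}\log_2n\rceil},\qquad r=s^\kappa,\qquad
t_0=\lceil40\ln n\rceil .
\end{equation}
Then $n^{1/\kappa}\le r\le2^\kappa n^{1/\kappa}$, and $B=4^{-b}A$ satisfies
$\norm{B}\le2^{-b}$.

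\subsection{Representation of the matrix by a block Krylov sequence}

For a matrix polynomial $W$ we write $Y\circ W=\sum_jB^jYW_j$. Note that
$f(B)(Y\circ W)=Y\circ(fW)$ for every scalar polynomial $f$. The following
property is maintained throughout the algorithm. The polynomials in it are
needed only in the analysis.

\begin{dfn}[Admissibility]
A matrix $Y\in\RR^{n\times m}$ is \emph{$(\ell,\rho)$-admissible} for $B$ if
\begin{equation}\label{eq:adm}
\Gamma(B)=Y\circ W+E,\qquad \deg W<\ell,\qquad |W|\le2^{b\ell},\qquad
\norm{E}\le2^{-\rho b\ell},
\end{equation}
for some real monic polynomial $\Gamma$ of degree $\ell$ with all zeros in
$|z|\le1/2$. A pair $X\in\ZZ^{m\times n}$, $Y\in\ZZ^{n\times m}$ with $m\le n$
and $\norm X,\norm Y\le2^b$ is $(\ell,\rho)$-admissible if $Y$ is so for $B$
and $X^T$ is so for $B^T$.
\end{dfn}

For an admissible pair we write the two relations as
\begin{equation}\label{eq:adm2}
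\Gamma_Y(B)=\sum_{j<\ell}B^jYW_{Y,j}+E_Y,\qquad
\Gamma_X(B)=\sum_{j<\ell}W_{X,j}XB^j+E_X .
\end{equation}
We abbreviate $q=2^{b\ell}$. In bounds such as $q^{O(1)-\rho}$ and $r^{O(1)}$
the implied constant is absolute.

\begin{lem}[Amplification]\label{lem:amp}
If $Y$ is $(\ell,\rho)$-admissible, then it is $(t\ell,\rho)$-admissible for
every integer $t\ge1$.
\end{lem}
\begin{proof}
By induction on $t$, \eqref{eq:adm} gives
$\Gamma(B)^t=Y\circ\big(\sum_{i<t}\Gamma^{t-1-i}WE^i\big)+E^t$. The polynomial
in parentheses has degree less than $t\ell$ and norm at most
$t(3/2)^{(t-1)\ell}q\le q^t$.
\end{proof}

\subsection{Continuation of the sequences}

\begin{thm}[Exact continuation]\label{thm:cont}
Let $(X,Y)$ be $(\ell,\rho)$-admissible, where $\ell$ is a power of two and the
integer $\rho$ exceeds a sufficiently large absolute constant. From the terms
\eqref{eq:seq} with $i<8\ell$, the terms with $i<16\ell$ can be computed
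exactly in $\Ot(m^\omega\rho\ell^2b)$ bit operations.
\end{thm}
\begin{proof}
Call a sequence $(M_i)$ of square matrices \emph{$d$-recurrent} if, for every
$j\ge0$, there are matrix polynomials $P^{(j)},Q^{(j)}$ of degree less than $d$
and norm at most $q^{O(1)}$ such that, for all $i\ge0$, both
\[
M_{i+j}-\sum_{u<d}M_{i+u}Q^{(j)}_u\qquad\text{and}\qquad
M_{i+j}-\sum_{u<d}P^{(j)}_uM_{i+u}
\]
have norm at most $q^{O(1)-\rho}$. We use $d\in\{\ell,2\ell\}$. Let
$T=(M_{u+v})_{0\le u,v<d}$, and let $R_i$ and $C_i$ be the block row and the
block column formed from $M_i,\dots,M_{i+d-1}$. Lemma~\ref{lem:skel}, with a
suitable power of two $\delta=q^{O(1)-\rho}$, gives
\begin{equation}\label{eq:extra}
\norm{M_{i+j}-R_iT^+C_j}\le q^{O(1)-\rho},\qquad
T^+=(\delta^2I+T^TT)^{-1}T^T .
\end{equation}
If $N\ge2d$ terms are known, we take $j=N-d$ and $0\le i\le N-d$. One
structured solve and one polynomial product then give approximations up to the
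index $2N-2d$. A $d$-recurrent sequence remains so when its terms are changed
by $q^{O(1)-\rho}$. Hence approximate data suffice, and the step can be applied
twice.

The sequence $(H_i)$ is $\ell$-recurrent. Indeed, Lemma~\ref{lem:div} gives
$z^j=\Gamma_Yf_1+f_2$ with $\deg f_2<\ell$ and $|f_1|,|f_2|\le4^\ell$, so that
\[
B^jY=Y\circ\big(W_Yf_1(B)Y+f_2I\big)+E_Yf_1(B)Y .
\]
We multiply this by $XB^i$, and argue in the same way for $XB^j$. Two
applications of \eqref{eq:extra} lead from $8\ell$ to $14\ell$ and then to
$26\ell$ terms. The entries of $H_i$ are multiples of $4^{-bi}\ge q^{-52}$, so
rounding makes them exact when $\rho$ is large.

We turn to the traces. Let $C=[Y,BY,\dots,B^{\ell-1}Y]$, let $O$ be the block
column of $X,XB,\dots,XB^{\ell-1}$, and let $T=OC=(H_{u+v})$. By
\eqref{eq:adm2}, Lemma~\ref{lem:skel} applies with $T_{21}=\Gamma_X(B)C$,
$T_{12}=O\Gamma_Y(B)$, $T_{22}=\Gamma_X(B)\Gamma_Y(B)$ and some
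$\delta=q^{O(1)-\rho}$. For $\Pi=CT^+O$ it gives
\begin{equation}\label{eq:proj}
\norm{\Gamma_X(B)(I-\Pi)\Gamma_Y(B)}\le q^{O(1)-\rho}.
\end{equation}
Set
\[
\sigma_i=\tr(\Pi B^i)=\sum_{u,v<\ell}\tr\big((T^+)_{vu}H_{u+v+i}\big),\qquad
\xi_i=\tau_i-\sigma_i .
\]
The numbers $\sigma_i$ with $i<16\ell$ are obtained by one polynomial product
from the known $H_i$ and the sums of $T^+$ along block antidiagonals. With
$\Gamma=\Gamma_X\Gamma_Y$ we have
\[
\sum_u\Gamma_u\xi_{i+u}=\tr\big(\Gamma_X(B)(I-\Pi)\Gamma_Y(B)B^i\big),
\]
which is at most $q^{O(1)-\rho}$ in modulus for all $i$, by \eqref{eq:proj}.
Division of $z^j$ by $\Gamma$ now shows that the scalar sequence $(\xi_i)$ is
$2\ell$-recurrent. Two applications of \eqref{eq:extra} lead from $8\ell$ to
$12\ell$ and then to $20\ell$ terms. Rounding $\xi_i+\sigma_i$ gives $\tau_i$.

All data have $O(\rho b\ell)$ bits, and this precision suffices. The Hankel
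matrices become Toeplitz when their block columns are reversed, so the cost
follows from Lemma~\ref{lem:toep}.
\end{proof}

\subsection{Selection of columns}

We fix a truncation order $\Lambda$, a power of two. As in \cite{KJH},
multiplication by a matrix polynomial $V$ modulo $z^\Lambda$ is represented by
\[
L(V)=\begin{bmatrix}V_0&&\\ \vdots&\ddots&\\ V_{\Lambda-1}&\cdots&V_0
\end{bmatrix},\qquad L(VW)=L(V)L(W).
\]
For real matrix polynomials $U,V$ with the same number of rows we define
\[
\Sigma_U=I+L(U)L(U)^T,\qquad
\psi(V\mid U)=\ln\det\Sigma_{[U,V]}-\ln\det\Sigma_U .
\]
We call $\psi(V\mid U)$ the \emph{volume} of $V$ relative to $U$. The matrix
$U$ may be empty. If $K=\Sigma_U^{-1/2}L(V)$, then
$\psi(V\mid U)=\ln\det(I+KK^T)\le\norm K_F^2$.

A \emph{filter} is a nonzero real polynomial $g$ whose modulus is at most $1$
on the unit disc, so that $\norm{L(g)}\le1$. Its \emph{weight} is
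\[
\wt(g)=-\frac1{2\pi}\int_0^{2\pi}\ln\big|g(2^{-b}e^{i\theta})\big|\,d\theta\ge0 .
\]
Weights add under multiplication. Filters are stored only modulo $z^\Lambda$.

For a power of two $m$ with $r<m\le n$, Lemma~\ref{lem:family} provides an
explicit family $\GG_m$ of $r^{O(1)}$ matrices $G\in\{0,\pm1\}^{m\times m/r}$
with $G^TG=rI$. Algorithm~\ref{alg:select} repeatedly takes the member of this
family that has the largest volume. When even that volume is small, a recursive
call on the chosen columns produces a filter, which is then applied to all
columns.

\begin{alg}[$\textsc{Select}(V,U,a)$]\label{alg:select}
\emph{Input:} $V$ with $m$ columns, $U$, and a bound $a\ge\psi(V\mid U)$.
\emph{Output:} a constant matrix $Z$ with $m$ rows, and a filter $g$.
\begin{enumerate}
\item If $m\le r$, let $d=\lceil\sqrt{a/b}\,\rceil$. For each column $y$ of
$V$, let $N_y=I+L(y)^T\Sigma_U^{-1}L(y)$, and let the coefficient vector of
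$g_y$ be the $d$th column of $(2r\Lambda N_y)^{-1}$, rounded to $O(b\Lambda)$
bits. Return the empty matrix $Z$ and $g=\prod_yg_y$.
\item Otherwise let $Z$ be empty, $g=1$ and $a'=4sa/r$. Repeat (a)--(c) until
$t_0$ recursive calls have been made in (b).
\begin{enumerate}
\item Compute $\psi(gVG/r\mid[U,VZ])$ with error at most $1$ for all
$G\in\GG_m$. Choose $G$ with the largest computed value.
\item If this value is at most $a'-1$, compute
$(Z',g')=\textsc{Select}(gVG/r,[U,VZ],a')$ and replace $g$ by $gg'/r$.
\item Replace $Z$ by $[Z,G/r]$.
\end{enumerate}
\item Return $Z$ and $4^{-b}g$.
\end{enumerate}
\end{alg}

\subsection{Algorithm}

For an $(\ell,\rho)$-admissible pair we apply the selection to the reversed
Krylov sequence, with
\begin{equation}\label{eq:V}
\Lambda=2\rho\ell,\qquad V(z)=q^\rho\sum_{i<\Lambda}H_iz^{\Lambda-1-i},\qquad
a=2n\rho b\ell .
\end{equation}
Let $c_0$ be an absolute constant, a power of two, that is large enough for
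Theorem~\ref{thm:cont} to apply to all $\rho\ge c_0$ and for
Theorem~\ref{thm:transfer} to hold.

\begin{alg}[Characteristic polynomial]\label{alg:main}\leavevmode
\begin{enumerate}
\item Let $m=n$, $\ell=r^5$ and $\rho=c_0^{\kappa^2+1}$. Compute $H_i=B^i$ and
$\tau_i$ for $i<8\ell$.
\item While $\ell<n$:
\begin{enumerate}
\item Extend both sequences to $i<8s\ell$ by Theorem~\ref{thm:cont}.
\item With \eqref{eq:V}, obtain $Z_Y$ from $\textsc{Select}(V,\emptyset,a)$ and
$Z_X$ from $\textsc{Select}(V^T,\emptyset,a)$. Pad both with zero columns to
width $m/s$.
\item Replace $H_i$ by $r^2Z_X^TH_iZ_Y$, and $(m,\ell,\rho)$ by
$(m/s,s\ell,\rho/c_0)$.
\end{enumerate}
\item Recover $\chi_A$ from $\tr A^i=4^{bi}\tau_i$, $1\le i\le n$.
\end{enumerate}
\end{alg}

Our main result is proved in Section~\ref{sec:cost}.

\begin{thm}[Main result]\label{thm:main}
Let $\nu>0$. If $\kappa$ is large enough in terms of $\nu$, then the
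deterministic Algorithm~\ref{alg:main} computes $\chi_A$ for every
$A\in\ZZ^{n\times n}$ with $\norm A\le2^b$ in $\Ot(n^{\omega+\nu}b)$ bit
operations.
\end{thm}

\section{A priori theory of the selection}\label{sec:theory}

We show that Step~2(b) of Algorithm~\ref{alg:main} preserves admissibility.
Section~\ref{sec:gain} bounds the volume of the best member of $\GG_m$ from
below by a potential. Section~\ref{sec:rest} shows that this potential decays
geometrically, and Section~\ref{sec:krylov} converts the outcome into a
relation of the form \eqref{eq:adm}.

Let $\mu=m/r$, and let $K$ be a real matrix acting on
$\RR^\Lambda\otimes\RR^m$. For $W\succeq0$ we set
\[
h_K(W)=\ln\det(I+KWK^T),\qquad
F(K)=\min_{0\prec D\preceq I_\Lambda}\big(h_K(D\otimes I)-\mu\ln\det D\big).
\]
Both terms are nonnegative, and the minimum is attained because the second term
is unbounded near singular $D$. The potential $F$ is never computed. The
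function $h=h_K$ is nondecreasing in $W$ and in $K^TK$, so $F$ is nondecreasing
in $K^TK$. Moreover,
\begin{align}
h(W')-h(W)&\le\ln\det W'-\ln\det W&&(0\prec W\preceq W'),\label{eq:h1}\\
h(W_0+W_1+4W_2)-h(W_0+W_1)&\le4\big(h(W_1+W_2)-h(W_1)\big)
&&(W_i\succeq0).\label{eq:h2}
\end{align}
The first inequality follows from $h(W)-\ln\det W=\ln\det(W^{-1}+K^TK)$. For
the second, note that $h(W_1+W)-h(W_1)=h_{K'}(W)$ with
$K'=(I+KW_1K^T)^{-1/2}K$. The matrix $K'^TK'$ decreases when $W_1$ increases,
and $\ln(1+4x)\le4\ln(1+x)$.

\subsection{A bound on the selected volume}\label{sec:gain}

We write $\EE$ for the mean over $G\in\GG_m$, and $\tr_m$ for the partial trace
over the factor $\RR^m$.

\begin{lem}[Volume bound]\label{lem:gain}
For every $K$ we have $\EE\,h_K(I\otimes GG^T)\ge F(K)/4$.
\end{lem}
\begin{proof}
Let $f(t)=F(\sqrt tK)$ and $\Phi(t)=\EE\,h_K(tI\otimes GG^T)$. Fix $t>0$ and a
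minimizer $D$ for $f(t)$, and set
\[
K_t=\sqrt t\,K(D^{1/2}\otimes I),\qquad
\Theta=K_t^T(I+K_tK_t^T)^{-1}K_t .
\]
Then $0\preceq\Theta\preceq I$ and $\Theta\preceq K_t^TK_t$. For a unit vector
$v$ and small $x\ge0$, the matrix $D^{1/2}(I-xvv^T)D^{1/2}$ is feasible. The
derivative of the objective at $x=0$ is $\mu-v^T(\tr_m\Theta)v$, and it must be
nonnegative. Hence $\tr_m\Theta\preceq\mu I$. For
$\Theta_G=(I\otimes G)^T\Theta(I\otimes G)$, Lemma~\ref{lem:family} now gives
\[
\EE\tr\Theta_G=\tr\Theta,\qquad \EE\tr\Theta_G^2\le3\tr\Theta .
\]

Let $\phi(x)=x/(1+x)$. The map $M\mapsto\tr\phi(M)$ is nondecreasing on
positive semidefinite matrices, and $\phi(x)\ge x/2-(x+x^2)/16$ for $x\ge0$.
Using first $D\preceq I$ and then $\Theta\preceq K_t^TK_t$, we obtain
\[
t\Phi'(t)=\EE\tr\phi\big(tK(I\otimes GG^T)K^T\big)
\ge\EE\tr\phi(\Theta_G)\ge\tfrac14\tr\Theta .
\]
The function $t'\mapsto h_K(t'D\otimes I)$ is concave, and its derivative at
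$t$ is $t^{-1}\tr\Theta$. Therefore $f(t')\le f(t)+4\Phi'(t)(t'-t)$ for $t'>t$.
Since $f(0+)=\Phi(0)=0$, summation over ever finer partitions gives
$f(1)\le4\Phi(1)$.
\end{proof}

\subsection{A bound on the remaining volume}\label{sec:rest}

With a state $(Z,g)$ of the loop in Algorithm~\ref{alg:select} we associate the
matrix
\begin{equation}\label{eq:K}
K=\Sigma_{[U,VZ]}^{-1/2}L(gV).
\end{equation}
The next lemma says that a filter found for the selected columns makes progress
on all columns.

\begin{lem}[Decay of the potential]\label{lem:decay}
Consider a pass through the loop in which a recursive call is made. Suppose
that it returns a filter $g'$ and a matrix $Z'$ with at most $\mu/s$ columns,
such that $\norm{Z'}\le1$ and
\begin{equation}\label{eq:child}
\psi\big(g'gVG/r\mid[U,VZ,gVGZ'/r]\big)\le1 .
\end{equation}
If $K$ and $K_+$ are the matrices \eqref{eq:K} before and after the pass, then
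$F(K_+)\le0.9\,F(K)+5$.
\end{lem}
\begin{proof}
Write $h=h_K$ and $J=L(g')$, so that $\norm J\le1$. The matrix $P=GG^T/r$ is an
orthogonal projector of rank $\mu$. The selected volume is
$\psi_*=h(I\otimes P/r)$, and Lemma~\ref{lem:gain} applied to $K/r$ gives
\begin{equation}\label{eq:psistar}
\psi_*\ge F(K/r)/4-2 .
\end{equation}

Given $0\prec D\preceq I$, let $E=(I-D)^{1/2}$ and
\[
D'=\big(I+J^T(D^{-1}-I)J\big)^{-1},\qquad D_1=D+EJJ^TE .
\]
Then $0\prec D'\preceq I$ and $0\prec D_1\preceq I$, and
\begin{equation}\label{eq:D}
JD'J^T\preceq D,\qquad \det D_1\det D'=\det D,\qquad D_1\preceq3D+2JJ^T .
\end{equation}
The first relation is equivalent to $J^TD^{-1}J\preceq D'^{-1}$, which holds
because $J^TJ\preceq I$. The second follows from $ED^{-1}E=D^{-1}-I$. For the
third, write $EJ=J-(I-E)J$ and use $(I-E)^2\preceq D$.

Since $\norm{L(g)}\le1$, appending $VG/r$ increases $\Sigma$ at least as much
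as appending $gVG/r$. Together with $JD'J^T\preceq D$ this gives
\begin{equation}\label{eq:Kplus}
h_{K_+}(D'\otimes I)\le h\big(I\otimes P/r+D\otimes I/r^2\big)-\psi_*
\le h_{K/r}(D\otimes I).
\end{equation}
As $\det D'\ge\det D$, we conclude that $F(K_+)\le F(K/r)$.

Now let $D$ be a minimizer for $F(K)$. Let $P'$ be the orthogonal projector
onto the range of $GZ'$, and let
$W_1=I\otimes GZ'Z'^TG^T/r^2\preceq I\otimes P'/r$. Assumption
\eqref{eq:child} reads $h(W_1+JJ^T\otimes P/r)-h(W_1)\le1$. We use, in this
order, monotonicity, \eqref{eq:h1}, \eqref{eq:D}, \eqref{eq:h2}, $r\ge7$ and
again \eqref{eq:h1}:
\begin{align*}
h\big(I\otimes P/r+D\otimes I/r^2\big)
&\le h\big(\tfrac2r(I\otimes P+D\otimes(I-P))\big)\\
&\le h\big(\tfrac2r(D_1\otimes P+D\otimes(I-P))\big)-\mu\ln\det D_1\\
&\le h\big(\tfrac6rD\otimes I+W_1+\tfrac4rJJ^T\otimes P\big)-\mu\ln\det D_1\\
&\le4+h\big(\tfrac6rD\otimes I+W_1\big)-\mu\ln\det D_1\\
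&\le4+h\big(I\otimes P'+D\otimes(I-P')\big)-\mu\ln\det D_1\\
&\le4+h(D\otimes I)-\tfrac\mu s\ln\det D-\mu\ln\det D_1 .
\end{align*}
We insert this in \eqref{eq:Kplus}, subtract $\mu\ln\det D'$ and use
\eqref{eq:D}. The result is
\[
F(K_+)+\psi_*\le4+(1+1/s)F(K).
\]
By \eqref{eq:psistar}, $\psi_*\ge F(K_+)/4-2$. The claim follows since $s\ge8$.
\end{proof}

\begin{thm}[Selection bound]\label{thm:select}
Let $V$ have $m$ columns, where $m\le n$ is a power of two, and suppose that
\[
|V|\le2^{b\Lambda},\qquad \psi(V\mid\emptyset)\le a,\qquad mb\le a\le n^3b,
\qquad 2r\sqrt{a/(mb)}\le\Lambda\le2^b .
\]
Then $\textsc{Select}(V,\emptyset,a)$ returns a filter $g$ and a matrix $Z$
with at most $m/s$ columns, such that $rZ$ is integral and
\[
\norm Z\le1,\qquad \psi(gV\mid VZ)\le1,\qquad
\wt(g)=O\big(t_0^\kappa r^2\sqrt{ab/m}\,\big).
\]
There are at most $t_0^\kappa$ calls in total, and each makes at most $r/s$
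passes through its loop.
\end{thm}
\begin{proof}
Denote the initial values by $m_0$ and $a_0$. Each level of recursion divides
$m$ by $r$ and multiplies $a/m$ by $4s$. The depth is at most $\kappa-1$, which
bounds the number of calls. In every call we have $b\le a\le a_0$ and
$\norm{L(V)}\le2^{b\Lambda}$, and the test in Step~2(b) guarantees
$\psi(V\mid U)\le a$. In a terminal call,
\begin{equation}\label{eq:aterm}
a\le r(4s)^{\kappa-1}a_0/m_0\le r^2a_0/m_0,
\end{equation}
so that $d\le\Lambda$. We prove by induction that every call returns a filter
$g$ and at most $m/s$ columns, with $\norm Z\le1$ and
$\psi(gV\mid[U,VZ])\le1$.

\emph{Terminal calls.} Let $S=L(zI)$ denote the shift, for any block size. It
commutes with $L(U)$ and $L(y)$. Hence $S\Sigma_US^T\preceq\Sigma_U$, which is
equivalent to $S^T\Sigma_U^{-1}S\preceq\Sigma_U^{-1}$. It follows that
$S^TN_yS\preceq N_y$, and thus $SN_y^{-1}S^T\preceq N_y^{-1}$. In particular,
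the diagonal of $N_y^{-1}$ is nondecreasing. We have $N_y^{-1}\preceq I$ and
$\ln\det N_y=\psi(y\mid U)\le a$. By interlacing, the leading minor of order
$d$ of $N_y^{-1}$ is at least $e^{-a}$, so Hadamard's inequality gives
\[
e^{-a/d}\le(N_y^{-1})_{dd}\le1 .
\]
Both $\norm{N_y}$ and $e^{a/d}$ are at most $2^{O(b\Lambda)}$. After rounding,
the coefficient vector of $g_y$ therefore satisfies
$g_y^TN_yg_y\le(r\Lambda)^{-2}$, and the coefficient of $z^{d-1}$ is at least
$e^{-a/d}/(4r\Lambda)$. The first bound shows that $g_y$ is a filter, and that
\[
\psi(gV\mid U)\le\sum_y\norm{\Sigma_U^{-1/2}L(g_yy)}_F^2
\le\sum_y\sum_{i<\Lambda}(S^ig_y)^TN_y(S^ig_y)\le1 .
\]
The $i$th coefficient of a polynomial of degree less than $\Lambda$ is at most
$\Lambda^i$ times its Mahler measure. Applied to $g_y(2^{-b}z)$, this gives
\begin{equation}\label{eq:wtterm}
\wt(g_y)\le a/d+\ln(4r\Lambda)+d\ln(2^b\Lambda)=O(\sqrt{ab}).
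\end{equation}

\emph{Other calls.} Each block $G/r$ has squared norm $1/r$, so $\norm Z\le1$
during the first $r$ passes. During these passes the increments
$\psi(VG/r\mid[U,VZ])$ add up to $\psi(VZ\mid U)\le\psi(V\mid U)\le a$. In a
pass without a recursive call, the increment is at least
\[
\psi(gVG/r\mid[U,VZ])\ge a'-2\ge2sa/r .
\]
There are thus at most $r/(2s)$ such passes. Since $t_0\le r/(2s)$, the loop
ends after at most $r/s$ passes, with at most $m/s$ columns.

Initially $F(K)\le a$, as the choice $D=I$ shows. A pass without a recursive
call does not increase $F(K)$. To the other passes Lemma~\ref{lem:decay}
applies, by the induction hypothesis. At the end,
$F(K)\le0.9^{t_0}a+50\le b$. A minimizer $D$ then satisfies $D\succeq e^{-b}I$
and $\norm{K(D^{1/2}\otimes I)}_F^2\le e^b$. Hence
$\psi(4^{-b}gV\mid[U,VZ])\le16^{-b}\norm K_F^2\le1$, which completes the
induction.

Finally, by \eqref{eq:aterm} and \eqref{eq:wtterm}, each terminal call
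contributes $O(r^2\sqrt{a_0b/m_0})$ to the weight. The scalar factors in each
other call contribute $t_0\ln r+b\ln4=O(b)$.
\end{proof}

\subsection{A bound on the Krylov error}\label{sec:krylov}

\begin{thm}[Admissibility of the selected columns]\label{thm:transfer}
The following holds for every sufficiently large absolute integer constant
$c_0$. Let $(X,Y)$ be $(\ell,\rho)$-admissible, and let $V$ and
$\Lambda\le2^b$ be given by \eqref{eq:V}. Suppose that $\norm Z\le1$ and that
$g$ is a filter with $\psi(gV\mid VZ)\le1$ and $\wt(g)\le b\ell/2$. Then $rYZ$
is $(c_0\ell,\rho/c_0)$-admissible.
\end{thm}
\begin{proof}
It suffices to treat $Y'=YZ$. The bound on the volume implies
$\norm{\Sigma_{VZ}^{-1/2}L(gV)}\le2$. Since
$\Sigma_{VZ}=[I,L(VZ)][I,L(VZ)]^T$, the matrix $L(gV)$ equals $[I,L(VZ)]$ times
a matrix of norm at most $2$. Its first block column gives
\[
gV\equiv VZW_1+E_1\pmod{z^\Lambda},
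\]
where $W_1$ and $E_1$ are matrix polynomials of degree less than $\Lambda$
whose coefficients have norm at most $2$. Let $\Delta=g(B)Y-Y'\circ W_1$, so
that $\norm\Delta\le q^{O(1)}$. The coefficient of $z^{\Lambda-1-i}$ in
$gV-VZW_1$ is $q^\rho XB^i\Delta$ with the terms containing $B^j$,
$j\ge\Lambda$, left out. As $\norm B^\Lambda\le q^{-2\rho}$, we obtain
$\norm{XB^i\Delta}\le q^{O(1)-\rho}$ for $i<\ell$. The second relation in
\eqref{eq:adm2} then gives $\norm{\Gamma_X(B)\Delta}\le q^{O(1)-\rho}$. The
first relation gives
\[
(g\Gamma_X\Gamma_Y)(B)=Y'\circ(\Gamma_XW_1W_Y)
+(\Gamma_X(B)\Delta)\circ W_Y+(g\Gamma_X)(B)E_Y,
\]
where the last two terms have norm at most $q^{O(1)-\rho}$.

By Lemma~\ref{lem:monic}, $g(B)M=\gamma(B)$, where $\gamma$ is monic of degree
at most $\ell$ with zeros in $|z|\le1/2$, and $\norm M\le q^{O(1)}$. Choose
$j\ge(c_0-3)\ell$ so that $\Gamma=z^j\gamma\Gamma_X\Gamma_Y$ has degree
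$c_0\ell$. Multiplication by $MB^j$ on the right yields
\[
\Gamma(B)=Y'\circ W_2+E_2,\qquad |W_2|\le q^{O(1)-c_0},\qquad
\norm{E_2}\le q^{O(1)-c_0-\rho},
\]
with implied constants independent of $c_0$.

It remains to lower the degree of $W_2$. Lemma~\ref{lem:div} gives
$W_2=\Gamma Q+R$ with $\deg R<c_0\ell$ and
$|Q|,|R|\le4^{c_0\ell}|W_2|\le q^{O(1)-c_0/2}$. Thus
\[
\Gamma(B)(I-Y'\circ Q)=Y'\circ R+E_2 .
\]
For large $c_0$ we have $\norm{Y'\circ Q}\le1/2$, $|R|\le1/2$ and
$\norm{E_2}\le q^{-\rho}/2$. Multiplying by $(I-Y'\circ Q)^{-1}$ on the right
gives \eqref{eq:adm} with the parameters $(c_0\ell,\rho/c_0)$.
\end{proof}

\section{Bit complexity of the algorithm}\label{sec:cost}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Throughout Algorithm~\ref{alg:main} we have $m\ell=r^5n$. Since
$s^{\kappa^2}\ge n$, there are at most $\kappa^2$ iterations, so $\rho\ge c_0$,
and $\rho$ is bounded in terms of $\kappa$. We claim that, whenever the loop
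condition is tested, the stored data are the terms \eqref{eq:seq} with
$i<8\ell$ for some $(\ell,\rho)$-admissible pair. Initially this holds with
$X=Y=I$, $\Gamma=z^\ell$ and the constant polynomial $W=B^\ell$.

By Lemma~\ref{lem:amp}, Theorem~\ref{thm:cont} applies with
$\ell,2\ell,\dots,s\ell/2$, so Step~2(a) is correct. It provides all terms of
$V$, because $\Lambda\le8s\ell$.

We next check the hypotheses of Theorem~\ref{thm:select}. We have
$|V|\le2\cdot4^bq^\rho\le2^{b\Lambda}$. After reversal of its block rows,
$L(V)$ differs from $q^\rho(H_{u+v})_{u,v<\Lambda}$ only in the blocks with
$u+v\ge\Lambda$. The latter matrix has rank at most $n$, and the difference has
Frobenius norm at most $\Lambda\sqrt m\,4^bq^{-\rho}\le1$. Hence the squares of
the singular values of $L(V)$ beyond the $n$th add up to at most $1$, and
\[
\psi(V\mid\emptyset)\le n\ln(1+|V|^2)+1\le a .
\]
The other hypotheses follow from $\ell<n$, $m\le n$ and
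$\sqrt{a/(mb)}=\ell\sqrt{2\rho}\,r^{-5/2}$. The theorem gives
\[
\wt(g)=O\big(t_0^\kappa\sqrt{\rho/r}\,b\ell\big)\le b\ell/2 .
\]
By Theorem~\ref{thm:transfer}, the integer matrix $rYZ_Y$ is
$(c_0\ell,\rho/c_0)$-admissible. Since $c_0$ divides $s$, it is also
$(s\ell,\rho/c_0)$-admissible, by Lemma~\ref{lem:amp}. The same argument
applies to $rX^TZ_X$ and $B^T$. The norms of $X$ and $Y$ never exceed
$r^{\kappa^2}\le2^b$. This proves the claim. When the loop ends, the traces
$\tau_1,\dots,\tau_n$ are therefore known exactly.

In Step~3 we use
\[
z^n\chi_A(1/z)\equiv\exp\Big(-\sum_{i=1}^n\frac{\tr A^i}{i}z^i\Big)
\pmod{z^{n+1}} .
\]
The coefficients are at most $(1+2^b)^n$ in modulus. We evaluate the
exponential by Newton iteration modulo an $O(nb)$-bit power of a prime between
$n$ and $2n$, which costs $\Ot(n^2b)$.

Step~1 costs $\Ot(n^\omega r^{10}b)$, and Step~2(a) costs
$\Ot(m^\omega s^2\ell^2b)$. Step~2(b) involves $r^{O(1)}$ volumes and terminal
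filters. Each volume is a difference of two logarithmic determinants as in
Lemma~\ref{lem:toep}. Each $N_y^{-1}$ is the principal submatrix, belonging to
$y$, of $(I+L([U,y])^TL([U,y]))^{-1}$, by the Schur complement formula. All
matrix polynomials that occur have at most $m$ rows and $O(m)$ columns. They
arise from $V$ by multiplication with $r^{O(1)}$ factors of $O(b\Lambda)$ bits,
so their coefficients have $r^{O(1)}b\Lambda$ bits. By Lemma~\ref{lem:toep}, one
iteration thus costs
\[
r^{O(1)}\Ot(m^\omega\ell^2b)=r^{O(1)}\Ot(m^{\omega-2}n^2b)
\le r^{O(1)}\Ot(n^\omega b).
\]
The exponent of $r$ is absolute and $r\le2^\kappa n^{1/\kappa}$, so the theorem
follows for large $\kappa$.
\end{proof}

The result carries over to the numerical eigenvalue problem. The randomized
algorithm of \cite{BGKS} attains a small backward error in nearly matrix
multiplication time. For a defective matrix, however, a backward error $\delta$
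can move the eigenvalues by $\delta^{1/n}$. The following bound is
deterministic and concerns the forward error.

\begin{cor}[Eigenvalues]
Let $\nu>0$. All eigenvalues of a matrix $A\in\ZZ^{n\times n}$ with
$\norm A\le2^b$, counted with multiplicity, can be computed deterministically
to absolute error $2^{-b}$ in $\Ot(n^{\omega+\nu}b)$ bit operations.
\end{cor}
\begin{proof}
Pan \cite{Pan} shows that, for $\beta\ge n\log_2n$, the zeros of a polynomial
of degree $n$ with all zeros in the unit disc can be computed to error
$2^{2-\beta/n}$ in $\Ot(n\beta)$ bit operations. We apply this to
$\chi_B(z)=4^{-bn}\chi_A(4^bz)$ with $\beta=n(3b+2)$.
\end{proof}

\section{Conclusions and outlook}

The characteristic polynomial of an integer matrix can be computed
deterministically with the exponent of matrix multiplication, at a cost that is
nearly linear in the length of the entries. The result is asymptotic. The
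constants are large, and we have not implemented the algorithm. We do not know
whether the factor $n^\nu$ can be replaced by a power of $\log n$. The
selection and the regularization rely on the order of the real numbers, so the
proof does not cover polynomial matrices over finite fields.

\appendix

\section{Technical lemmas for polynomials and projections}

\begin{lem}[Division]\label{lem:div}
Let $\Gamma$ be monic of degree $d\ge1$ with all zeros in $|z|\le1/2$. Every
matrix polynomial $W$ can be written as $W=\Gamma Q+R$ with $\deg R<d$ and
$|Q|,|R|\le4^d|W|$.
\end{lem}
\begin{proof}
The quotient of $z^j$ by $z-\lambda$ is $\sum_{i<j}\lambda^iz^{j-1-i}$, which
has norm at most $2$ if $|\lambda|\le1/2$. Dividing by one linear factor at a
time gives $|Q|\le2^d|W|$. Since $|\Gamma|\le(3/2)^d$, we get
$|R|\le(1+3^d)|W|$.
\end{proof}

\begin{lem}[Monic part of a filter]\label{lem:monic}
Let $g$ be a filter of weight $w$. There are a real monic polynomial $\gamma$
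of degree at most $2w/b$, with all zeros in $|z|\le1/2$, and a matrix $M$ with
$\norm M\le e^{4w}$, such that $g(B)M=\gamma(B)$.
\end{lem}
\begin{proof}
Let $\eta=2^{-b}$, let $\lambda_1,\dots,\lambda_d$ be the zeros of $g$ in
$|z|<2\eta$, and set $\gamma=\prod_i(z-\lambda_i)$. Write
$g=u\prod_i(z-\lambda_i)/(1-\overline{\lambda_i}z)$. By the maximum principle,
$u$ is bounded by $1$ on the unit disc. Thus $-\ln|u(z)|$ is nonnegative and
harmonic in $|z|<2\eta$. On $|z|=\eta$ each Blaschke factor has modulus at most
$4\eta\le e^{-b/2}$, so that $w\ge db/2-\ln|u(0)|$. This bounds $d$, and
Harnack's inequality gives $|u(z)|\ge e^{-3w}$ for $|z|\le\eta$. Hence
$\gamma/g$ is holomorphic in $|z|<2\eta$ and bounded by $2^de^{3w}\le e^{4w}$
on $|z|\le\eta$. Since $\norm B\le\eta$, von Neumann's inequality gives the
claim for $M=(\gamma/g)(B)$.
\end{proof}

\begin{lem}[Regularized skeleton]\label{lem:skel}
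Let $\delta>0$, $R\ge1$ and $\norm P,\norm Q\le R$. Suppose that $T_{21}-PT$,
$T_{12}-TQ$ and $T_{22}-T_{21}Q$ have norm at most $\delta$. Then
$T^+=(\delta^2I+T^TT)^{-1}T^T$ satisfies
$\norm{T_{22}-T_{21}T^+T_{12}}\le5R^2\delta$.
\end{lem}
\begin{proof}
The singular value decomposition shows that $\delta T^+$, $TT^+$, $I-T^+T$ and
$\delta^{-1}T(I-T^+T)$ have norm at most $1$. Hence $\norm{T_{21}T^+}\le R+1$
and $\norm{T_{21}(I-T^+T)}\le(R+1)\delta$. The claim follows from
\[
T_{22}-T_{21}T^+T_{12}=(T_{22}-T_{21}Q)+T_{21}(I-T^+T)Q-T_{21}T^+(T_{12}-TQ).
\qedhere
\]
\end{proof}

\begin{lem}[Explicit projections]\label{lem:family}
Let $m$ be a power of two with $r<m\le n$, and let $\mu=m/r$. There is an
explicit family $\GG_m$ of $r^{O(1)}$ matrices $G\in\{0,\pm1\}^{m\times\mu}$
with $G^TG=rI$ and the following property. For every symmetric matrix $\Theta$
on $\RR^\Lambda\otimes\RR^m$, the matrices
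$\Theta_G=(I\otimes G)^T\Theta(I\otimes G)$ satisfy
\[
\EE\tr\Theta_G=\tr\Theta,\qquad
\EE\norm{\Theta_G}_F^2\le2\norm\Theta_F^2+\mu^{-1}\norm{\tr_m\Theta}_F^2 .
\]
\end{lem}
\begin{proof}
Let $\mu=2^p$, and index the unit vectors of $\RR^\mu$ by $\FF_2^p$. The signed
permutation matrices $U_{u,v}:e_x\mapsto(-1)^{v\cdot x}e_{x+u}$ form an
orthogonal basis of $\RR^{\mu\times\mu}$, and
\[
U_{u,v}^TU_{u',v'}U_{u,v}=(-1)^{u\cdot v'+v\cdot u'}U_{u',v'} .
\]
Let $\FF$ be the smallest field of characteristic two with at least $2pr$
elements, and let $\Tr:\FF\to\FF_2$ be its trace. For $x,y\in\FF$ let
$U(x,y)=U_{u,v}$, where $(u,v)=(\Tr(x^iy))_{0\le i<2p}$. A nonzero linear form
in $(u,v)$ equals $\Tr(f(x)y)$ for a nonzero polynomial $f$ of degree less than
$2p$. The mean of the corresponding sign over $x$ and $y$ is the proportion of
zeros of $f$, which is at most $1/r$. Let $U=U(x,y)$ act on the last factor of
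$\RR^\Lambda\otimes\RR^\mu$. Expansion in the basis above shows that the mean
$\mathcal E(M)$ of $U^TMU$ satisfies
\begin{equation}\label{eq:channel}
\norm{\mathcal E(M)}_F^2\le\mu^{-1}\norm{\tr_\mu M}_F^2+r^{-2}\norm M_F^2 .
\end{equation}

Fix distinct $\alpha_1,\dots,\alpha_r\in\FF$. For each triple $f_0,f_1,f_2$ of
polynomials over $\FF$ of degree at most $3$, set
$\epsilon_i=(-1)^{\Tr f_0(\alpha_i)}$ and $U_i=U(f_1(\alpha_i),f_2(\alpha_i))$,
and let $G$ be the block column of $\epsilon_1U_1,\dots,\epsilon_rU_r$. This
gives $(\#\FF)^{12}=r^{O(1)}$ matrices, counted with repetition. The signs are
four-wise independent and independent of the $U_i$, and the $U_i$ are pairwise
independent.

Split $\Theta$ into $r\times r$ blocks $\Theta_{ij}$, so that
$\Theta_G=\sum_{i,j}\epsilon_i\epsilon_jU_i^T\Theta_{ij}U_j$. Averaging over the
signs gives the first claim, and also
\[
\EE\norm{\Theta_G}_F^2\le\EE\Big\|\sum_iU_i^T\Theta_{ii}U_i\Big\|_F^2
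+2\sum_{i\ne j}\norm{\Theta_{ij}}_F^2 .
\]
By pairwise independence, the first term on the right is at most
$\sum_i\norm{\Theta_{ii}}_F^2+\norm{\mathcal E(M)}_F^2$, where
$M=\sum_i\Theta_{ii}$. We have $\tr_\mu M=\tr_m\Theta$ and
$\norm M_F^2\le r\sum_i\norm{\Theta_{ii}}_F^2$, so \eqref{eq:channel} completes
the proof.
\end{proof}

\section{A technical lemma for block Toeplitz matrices}

\begin{lem}[Structured computations]\label{lem:toep}
Let $d$ be a power of two, and let $K$ be block Toeplitz with $d\times d$
blocks, each of size at most $m\times m$. Suppose that its entries have at most
$\beta\ge\log_2(2md)$ bits before and after the binary point. The following can
be computed to absolute error $2^{-\beta}$ in $\Ot(m^\omega d\beta)$ bit
operations:
\begin{itemize}
\item[(i)] $\ln\det(I+K^TK)$;
\item[(ii)] the products of $(I+K^TK)^{-1}$ and of $(I+K^TK)^{-1}K^T$ with $m$
vectors whose entries have the same format;
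\item[(iii)] the sums of $(I+K^TK)^{-1}K^T$ along its block diagonals.
\end{itemize}
\end{lem}
\begin{proof}
The matrix $M=\left[\begin{smallmatrix}I&K\\-K^T&I\end{smallmatrix}\right]$ has
determinant $\det(I+K^TK)$, and both matrices in (ii) are blocks of $M^{-1}$.
After padding and a symmetric permutation, $M$ is block Toeplitz with square
blocks of order $O(m)$. We denote this order by $m$ again.

\emph{Conditioning.} For $0<\gamma\le1$, call $M$ \emph{$\gamma$-regular} if
the symmetric parts of $M$ and $M^{-1}$ are at least $\gamma I$. Then
$\norm M,\norm{M^{-1}}\le1/\gamma$, and a perturbation of norm at most
$\gamma^3/4$ leaves $M$ $(\gamma/2)$-regular. Our matrix satisfies $M+M^T=2I$,
so it is $\gamma$-regular with $\gamma=\norm M^{-2}\ge2^{-O(\beta)}$. Split $M$
into halves, and set
\[
M_*=M_{22}-M_{21}M_{11}^{-1}M_{12},\qquad
W=\begin{bmatrix}-M_{11}^{-1}M_{12}\\I\end{bmatrix},\qquad
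W'=\begin{bmatrix}-M_{21}M_{11}^{-1}&I\end{bmatrix}.
\]
We have $x^TM_*x=(Wx)^TM(Wx)$, and $M_*^{-1}$ is a principal block of $M^{-1}$.
Hence $M_*$ is $\gamma$-regular. So is $M_{11}$, because $M_{11}^{-1}$ is a
Schur complement in $M^{-1}$.

\emph{Recursion.} Let $S$ be the block shift, and let $e$ and $f$ be the first
and last block columns of the identity, each of the appropriate size. A
\emph{generator} of $M$ is a pair $(U,V)$ with $M-SMS^T=UV^T$. Equivalently,
$M=L(U)L(V)^T$, where the block rows of $U$ and $V$ are read as polynomial
coefficients. Given a generator, $M$ and $M^T$ are applied by two polynomial
products. The initial matrix has a generator of width $2m$. For
$\nabla M=MS-SM$, direct calculation gives
\begin{align*}
\nabla M&=UV^TS-SMff^T, & M-SMS^T&=(\nabla M)S^T+Mee^T,\\
\nabla(M^{-1})&=-M^{-1}(\nabla M)M^{-1}, &
\nabla M_*&=W'(\nabla M)W+M_*ef^TM_{11}^{-1}M_{12}.
\end{align*}
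The upper halves of $U$ and $V$ generate $M_{11}$, and a recursive call gives a
generator of $M_{11}^{-1}$. The identities then give a generator of $M_*$ that
is wider than $(U,V)$ by $3m$. A second recursive call gives a generator of
$M_*^{-1}$. We can now apply $M^{-1}$ and $M^{-T}$ by block elimination, and
the identities give a generator of $M^{-1}$ that is wider than $(U,V)$ by $2m$.
Also $\det M=\det M_{11}\det M_*$. When a single block is left, the same
recursion continues with dense matrices. All widths are $O(m\log(2d))$, and
each call performs $O(1)$ polynomial products. At a working precision of $p$
bits, the total cost is $\Ot(m^\omega dp)$.

\emph{Precision.} The depth is $t=O(\log(2md))$. We measure the error of each
call with respect to the matrix defined by its own rounded input. If each
computed Schur complement is accurate to $\gamma^3/4$ for the current $\gamma$,
then $\gamma$ is at most halved per level, so it remains $2^{-O(\beta)}$. Each
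block of a new generator is $U$, $V$, $e$ or $f$ multiplied by $O(1)$ matrices
of norm $\gamma^{-O(1)}$. All generators therefore have norm $2^{O(\beta t)}$.
It follows that one call amplifies its own rounding errors, and the errors of
its two recursive calls, by at most $2^{O(\beta t)}$. This includes the effect
of the error in $M_*$ on $M_*^{-1}$ and on $\ln\det M_*$. A precision
$p=O(\beta t^2)$ thus suffices, both for the final result and for the assumed
accuracy of the Schur complements. This proves (i) and (ii).

Finally, the sum of $L(U)L(V)^T$ along its $k$th block diagonal is
$\sum_{i-j=k}(d-\max(i,j))U_iV_j^T$. Two polynomial products, one for $k\ge0$
and one for $k<0$, give all these sums for $M^{-1}$. This proves (iii).
\end{proof}

\end{document}
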